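\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Extinction profile of non-radial solutions of the supercritical fast diffusion equation in symmetric convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge 3$, $0<m<\frac{n-2}{n+2}$, and let $\Omega\subset\R^n$ be a smooth bounded strictly convex domain which is symmetric in the coordinate hyperplanes. Let $u$ solve $u_t=\Delta u^m$ in $\Omega$ with zero boundary value and with an initial value $u_0$ which has the same symmetry and for which $u_0^{-(1-m)/2}$ is convex. We prove that near its extinction time $u$ concentrates at the origin, becomes radially symmetric there, and converges to the self-similar solution of the second kind of King, Peletier and Zhang. After a correction by the Green function the convergence holds in relative error, uniformly in $\Omega$ and at a power rate. Neither $\Omega$ nor $u_0$ is assumed to be close to radial. For instance the result gives the exact extinction rate and profile of the solution with $u_0\equiv 1$ in every ellipsoid.
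\end{abstract}

\section{Introduction}

For $0<m<1$ the equation
\begin{equation}\label{fde}
u_t=\Delta u^m
\end{equation}
describes a diffusion which becomes faster as the density drops. J.G.~Berryman and C.J.~Holland \cite{BH} studied the problem
\begin{equation}\label{dp}
\left\{\begin{aligned}
u_t&=\Delta u^m&&\mbox{in }\Omega\times(0,\infty)\\
u&=0&&\mbox{on }\p\Omega\times(0,\infty)\\
u(\cdot,0)&=u_0\ge 0&&\mbox{in }\Omega
\end{aligned}\right.
\end{equation}
in a smooth bounded domain $\Omega\subset\R^n$ as a model of plasma diffusion. Every bounded solution of \eqref{dp} vanishes at a finite time $T$, and the basic question is to find its size and shape as $t\to T$.

When $\frac{n-2}{n+2}<m<1$, the solution approaches a separable solution $(T-t)^{\frac{1}{1-m}}S(x)$. This case is well understood through the work of Berryman and Holland, E.~Feireisl and F.~Simondon \cite{FS}, M.~Bonforte, G.~Grillo and J.L.~V\'azquez \cite{BGV}, M.~Bonforte and A.~Figalli \cite{BF1}, and B.~Choi, R.J.~McCann and C.~Seis \cite{CMS}. When $m=\frac{n-2}{n+2}$, \eqref{fde} is the Yamabe flow and logarithmic corrections appear. They were studied by V.A.~Galaktionov and J.R.~King \cite{GK}, Y.~Sire, J.~Wei and Y.~Zheng \cite{SWZ}, and T.~Jin and J.~Xiong \cite{JX2}. In the Sobolev supercritical range $0<m<\frac{n-2}{n+2}$ a star-shaped domain carries no bounded separable solution, and much less is known. The survey \cite{BF2} and the introduction of \cite{JX2} describe the state of this case.

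There is a natural candidate for the profile. Let $n\ge3$ and $0<m<\frac{n-2}{n+2}$. By the work of J.R.~King \cite{K} and of M.A.~Peletier and H.~Zhang \cite{PZ} (see also Chapter 7 of \cite{V}) there is a unique $b\in(0,\frac12)$ such that, with $\alpha=\frac{1-2b}{1-m}$, the problem
\begin{equation}\label{profile}
\Delta f^m+\alpha f-b\,x\cdot\nabla f=0\ \mbox{ in }\R^n,\qquad f(0)=1,\qquad \lim_{|x|\to\infty}|x|^{\frac{n-2}{m}}f(x)\in(0,\infty)
\end{equation}
has a positive smooth radially symmetric solution $f$. For $S\in\R$ and $\lambda>0$ the functions
\begin{equation*}
U_{S,\lambda}(x,t)=\lambda^{\frac{2}{1-m}}(S-t)^{\alpha}f\big(\lambda(S-t)^{-b}x\big),\qquad
\cC_S(x,t)=\left(\frac{C_\ast(S-t)}{|x|^2}\right)^{\frac{1}{1-m}},
\end{equation*}
where $C_\ast=\frac{2m(n-2-nm)}{1-m}$, solve \eqref{fde} for $t<S$, the second one away from $x=0$.

V.A.~Galaktionov and L.A.~Peletier \cite{GP} proved that $U_{T,\lambda}$ describes the extinction of a class of radially symmetric solutions in $\R^n$. For radially symmetric solutions in a ball, \cite{K}, \cite{GP} and \cite{GK} lead to a picture with $U_{T,\lambda}$ in the region $|x|=O((T-t)^b)$ and the Green function outside. An account is given in the introduction of \cite{SWZ}. It is then natural to ask whether a solution which is far from radial, in a domain which is far from a ball, forgets its shape and follows the same picture. As far as we know this has been open even for $u_0\equiv1$ in an ellipsoid. The length $(T-t)^b$ tends to zero, so Aleksandrov's reflection principle does not give radial symmetry on the relevant scale. The conformal invariance used by M.~del Pino and M.~S\'aez \cite{PS} for $m=\frac{n-2}{n+2}$ is also absent.

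We answer the question for a class of domains and data which involves no smallness condition. We call $\Omega$ a \emph{symmetric convex domain} if it is bounded, smooth and convex, $\p\Omega$ contains no segment, and $\Omega$ is invariant under each reflection $x_i\mapsto-x_i$. Let $G$ be its Green function and $\Gamma$ the fundamental solution of $-\Delta$. Our results are the following.

\begin{thm}\label{main}
Let $n\ge3$, $0<m<\frac{n-2}{n+2}$, and let $\Omega$ be a symmetric convex domain. Suppose that $u_0:\Omega\to(0,\infty)$ is even in each variable and that $u_0^{-\frac{1-m}{2}}$ is convex. Let $u$ be the solution of \eqref{dp} and $T$ its extinction time. Then there exist $\lambda>0$, $C>0$ and $\gamma=\gamma(n,m)>0$ such that for all $t<T$ close to $T$,
\begin{equation}\label{rel}
\sup_{x\in\Omega\setminus\{0\}}\left|\frac{u(x,t)^m}{U_{T,\lambda}(x,t)^m}\cdot\frac{\Gamma(x)}{G(x,0)}-1\right|\le C(T-t)^{\gamma}.
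\end{equation}
\end{thm}

The convexity hypothesis holds for every positive log-concave function, and in particular for constants. The inner and outer expansions can be read off from \eqref{rel}.

\begin{cor}
Under the hypotheses of Theorem \ref{main}, as $t\to T$,
\begin{align*}
(T-t)^{-\alpha}u((T-t)^by,t)&\to\lambda^{\frac{2}{1-m}}f(\lambda y)&&\mbox{uniformly in }\R^n,\\
(T-t)^{-m\alpha-(n-2)b}u(x,t)^m&\to c\,G(x,0)&&\mbox{locally uniformly in }\overline\Omega\setminus\{0\},
\end{align*}
where $c>0$ and $u$ is extended by zero. In particular $(T-t)^{-\alpha}\|u(\cdot,t)\|_{L^\infty}\to\lambda^{\frac{2}{1-m}}$.
\end{cor}

The first step of the proof does not use the convexity of the data. It shows that the solution concentrates at one point and that the separable rate fails by a power.

\begin{thm}\label{conc}
Let $n\ge3$, $0<m<\frac{n-2}{n+2}$, and let $\Omega$ be a symmetric convex domain. Let $0\le u_0\in L^\infty(\Omega)$, $u_0\not\equiv0$, be even in each variable and nonincreasing in each $|x_i|$. Then there exist $\delta,c,C>0$ such that for $x\in\Omega\setminus\{0\}$ and $T/2\le t<T$,
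\begin{equation*}
u(x,t)\le C(T-t)^{\frac{1}{1-m}}\min\Big(|x|^{-\frac{2}{1-m}},\,(T-t)^{\delta}|x|^{-n}\Big),\qquad u(0,t)\ge c\,(T-t)^{\frac{1}{1-m}-\delta}.
\end{equation*}
\end{thm}

Some condition on $\Omega$ is necessary, because an annulus carries a separable solution for every $m$. Convex domains without symmetry are not covered by our method.

Our approach resembles an idea which K.M.~Hui \cite{Hu} used for the Cauchy problem (see also \cite{DKS}). There the radial profile equation is integrated once. The resulting relation for $\int_0^rv\rho^{n-1}d\rho$ orders the profiles among themselves and against the singular solution, and the ordered families serve as barriers. We integrate the parabolic equation without radial symmetry. If $P$ is the Green potential of $u$, then the $n$ functions $h_i=-\p_iP/x_i$ all reduce to $r^{-n}\int_0^ru\rho^{n-1}d\rho$ in the radial case. The main new observation is that $\p_i\p_jP$, $i\ne j$, is a supersolution of the linearized equation in the quadrant $x_i,x_j>0$. This lets us compare the $h_i$ with each other, first up to a constant and then asymptotically. We then use self-similar solutions below $\cC_T$, as in \cite{Hu}, and the solutions $U_{T,\lambda}$, which cross $\cC_T$, as barriers to identify the limit.

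Several tools are borrowed. The equation for $P$ goes back to M.~Pierre \cite{Pi}, and the use of moving planes near the boundary to \cite{FLN}. The convexity of $u^{-\frac{1-m}{2}}$ was studied by K.A.~Lee and J.L.~V\'azquez \cite{LV}, and we prove what we need by the method of N.~Korevaar \cite{Ko}. Intersection comparison for radial solutions with a common extinction time is in the spirit of \cite{GP}. The last step is an improvement of flatness by compactness, as in \cite{S}.

Section two collects the properties of $P$ and of the self-similar solution. Theorem \ref{conc} is proved in section three, and asymptotic radial symmetry in section four. In section five we obtain the profile $f$ along a sequence of times, and in section six we complete the proof of Theorem \ref{main}.

Throughout the paper $n\ge3$, $0<m<\frac{n-2}{n+2}$, and
\[
\mu=\frac{2m}{1-m}<\frac{n-2}{2},\qquad \kappa=1+m\alpha=\alpha+2b=\frac{1}{1-m}-b\mu .
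\]
We write $B_r=\{|x|<r\}$ and $d(x)=\mbox{dist}(x,\p\Omega)$. The letters $c,C$ denote positive constants which do not depend on $t$, and $A\asymp B$ means $cB\le A\le CB$. Solutions of \eqref{dp} and their potentials are extended by zero outside $\Omega$, and all solutions are extended by zero after their extinction time.

\section{The integrated equation}

We use the following known facts about bounded solutions of \eqref{dp} (see \cite{BF2} and \cite{V}). They satisfy the comparison principle and the $L^1$ contraction principle. They are positive and smooth in $\Omega\times(0,T)$, and they are continuous on $\overline\Omega\times[0,\infty)$ if $u_0\in C(\overline\Omega)$ vanishes on $\p\Omega$. They satisfy the estimates of B\'enilan and Crandall,
\begin{equation}\label{bc}
u_t\le\frac{u}{(1-m)t},\qquad T-t\le C\|u(\cdot,t)\|_{L^{n(1-m)/2}}^{1-m}.
\end{equation}
By \cite{JX1}, $u^m\in C^2(\overline\Omega\times(0,T))$. A solution of \eqref{fde} which lies between two positive constants satisfies interior estimates of every order \cite{LSU} and is real analytic in $x$ \cite{F}.

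Let $P(x,t)=\int_\Omega G(x,y)u(y,t)\,dy$. Then
\begin{equation}\label{pot}
P(x,t)=\int_t^Tu^m(x,t')\,dt',\qquad P_t=-(-\Delta P)^m .
\end{equation}
The first inequality in \eqref{bc} gives, for $0<\tau<t$,
\begin{equation}\label{dq}
\Big(1+\frac{\tau}{t}\Big)^{-\frac{m}{1-m}}\frac{P(x,t)-P(x,t+\tau)}{\tau}\le u^m(x,t)\le\Big(1-\frac{\tau}{t}\Big)^{-\frac{m}{1-m}}\frac{P(x,t-\tau)-P(x,t)}{\tau}.
\end{equation}
In particular $u^m\ge c(t)P$, so the outer normal derivative of $u^m$ is negative for $0<t<T$. For $t\ge T/4$, \eqref{bc} gives $\Delta u^m\le Cu^m$. Hence the weak Harnack inequality (Theorem 8.18 of \cite{GT}) applies at each time:
\begin{equation}\label{wh}
r^{-n}\int_{B_{2r}(x)}u^m\le C\inf_{B_r(x)}u^m\qquad\mbox{if }B_{4r}(x)\subset\Omega .
\end{equation}

If $P$ and $\widetilde P$ solve the differential equation in \eqref{pot}, with $u=-\Delta P>0$ and $\widetilde u=-\Delta\widetilde P>0$, then
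\begin{equation}\label{diff}
(P-\widetilde P)_t=\widetilde a\,\Delta(P-\widetilde P),\qquad \widetilde a=m\int_0^1(\sigma u+(1-\sigma)\widetilde u)^{m-1}d\sigma\ge m\max(u,\widetilde u)^{m-1}.
\end{equation}
Since $-(-\Delta P)^m$ is increasing in $\Delta P$, superharmonic classical subsolutions and supersolutions of \eqref{pot} obey the comparison principle. A constant may be added to a solution. By the concavity of $u\mapsto u^m$, a convex combination of solutions is a supersolution.

\begin{lem}\label{convex}
Under the hypotheses of Theorem \ref{main}, $v=u^{-\frac{1-m}{2}}$ is convex in $x$ for $0<t<T$.
\end{lem}
\begin{proof}
Let $v_0=u_0^{-\frac{1-m}{2}}$ and $s_e=\max_{\overline\Omega}x\cdot e$. We approximate $v_0$ by a mollification of $v_0((1-\e)x)$ plus $\e\int_{S^{n-1}}(s_e-x\cdot e)^{-n}de$. By the $L^1$ contraction principle we may thus assume that $v_0$ is smooth in $\Omega$ and tends to $\infty$ at $\p\Omega$. The function $v$ satisfies
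\[
v_t=m\big(v^2\Delta v-(\mu+1)v|\nabla v|^2\big).
\]
Let $0<\sigma<1$ and $t_1<T$. Then $\widetilde v(z,t)=v(\sigma z,\sigma^2t)$ satisfies the same equation and is smooth on $\overline\Omega\times[0,t_1]$. Put
\[
K(x,y,t)=\widetilde v\Big(\frac{x+y}{2},t\Big)-\overline v,\qquad \overline v=\frac{v(x,t)+v(y,t)}{2}.
\]
Since $v_0$ is convex and even, $K\le0$ at $t=0$. Also $K\to-\infty$ as $x$ or $y$ tends to $\p\Omega$.

Let $N>2m\sup\widetilde v|\Delta\widetilde v|$ and suppose that $e^{-Nt}K$ has a positive maximum on $\Omega\times\Omega\times[0,t_1]$. At this point the gradients of $v$ at $x$ and $y$ and of $\widetilde v$ at $\frac{x+y}2$ coincide. Taking second derivatives of $K$ in the directions $(v(x)e_i,v(y)e_i)$ and summing over $i$, we get
$2\overline v^2\Delta\widetilde v\le v(x)^2\Delta v(x)+v(y)^2\Delta v(y)$. Hence
\[
NK\le K_t\le m(\widetilde v^2-\overline v^2)\Delta\widetilde v-m(\mu+1)|\nabla\widetilde v|^2K\le 2m\widetilde v|\Delta\widetilde v|K,
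\]
which is impossible. So $K\le0$, and we let $\sigma\to1$.
\end{proof}

Let $F=\Gamma\ast f$. Since $\frac{n-2}{m}>n+2$, we have $f\le C(1+r)^{-n-2}$, $F\asymp(1+r)^{2-n}$ and
\begin{equation}\label{Fbd}
(1+r)|F'|+(1+r)^2|F''|\le CF.
\end{equation}
By \eqref{profile} the function $f^m-\kappa F+brF'$ is harmonic, and it vanishes at infinity. Hence
\begin{equation}\label{Feq}
f^m=\kappa F-brF',\qquad \kappa F\le f^m\le CF.
\end{equation}
Thus the potential $\Pi_{S,\lambda}(x,t)=\lambda^\mu(S-t)^\kappa F(\lambda(S-t)^{-b}x)$ of $U_{S,\lambda}$ solves the differential equation in \eqref{pot}.

\begin{lem}\label{qlem}
Let $q=-F'/r=r^{-n}\int_0^rf\rho^{n-1}d\rho$ and $a=mf^{m-1}$. Then
\begin{equation}\label{qeq}
a\Big(q''+\frac{n+1}{r}q'\Big)-brq'+\alpha q=0,
\end{equation}
and $q'<0$, $f'<0$ for $r>0$. Moreover $f(\rho_0)>(C_\ast/\rho_0^2)^{\frac1{1-m}}$ for some $\rho_0>0$.
\end{lem}
\begin{proof}
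Differentiating \eqref{Feq} gives $af'=-\alpha rq+br^2q'$. Since $f=nq+rq'$, this is \eqref{qeq}. With
\begin{equation}\label{omega}
\omega(r)=\exp\Big(-\int_0^r\frac{b\rho}{a(\rho)}\,d\rho\Big)
\end{equation}
we get $(r^{n+1}\omega q')'<0$. Hence $q'<0$, and so $f'<0$.

Suppose that $U_{1,1}\le\cC_1$ at $t=0$. By uniqueness for the radial equation in \eqref{profile} the two functions cannot touch, and their ratio tends to $0$ as $r\to0$ and as $r\to\infty$. So $U_{1,1}\le\cC_S$ at $t=0$ for some $S<1$. Then $U_{1,1}$ vanishes at time $S$, which is false.
\end{proof}

\section{Concentration at the origin}

This section is devoted to Theorem \ref{conc}, whose hypotheses we assume. They follow from those of Theorem \ref{main}. By uniqueness and by comparison with reflections in the planes $x_i=\mbox{const}$, $u(\cdot,t)$ is even in each variable and nonincreasing in each $|x_i|$. By \eqref{pot} the same holds for $P$. Let
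\[
M(t)=\int_\Omega u\,dx,\qquad p_i=-\p_iP,\qquad h_i=\frac{p_i}{x_i}.
\]
The functions $h_i$ are smooth, even in each variable and nonnegative. We begin with estimates on a surface close to $\p\Omega$.

\begin{lem}\label{collar}
There is $\delta_1>0$ such that $\Omega_1=\{x\in\Omega:d(x)>\delta_1\}$ contains $0$ and, for $T/2\le t<T$ and $i\neq j$,
\[
P\ge cMd\ \mbox{ in }\Omega,\qquad h_i\ge cM\ \mbox{ in }\overline\Omega_1,\qquad h_i\le CM\ \mbox{ and }\ |\p_i\p_jP|\le CM|x_i|\ \mbox{ on }\p\Omega_1 .
\]
\end{lem}
\begin{proof}
For a unit vector $e$ let $\Sigma_e(\delta)=\{x\in\overline\Omega:x\cdot e>s_e-\delta\}$, where $s_e=\max_{\overline\Omega}x\cdot e$. As $\delta\to0$ this cap shrinks, uniformly in $e$, to the boundary point with outer normal $\nu=e$. Fix a small $\delta$ such that $\nu\cdot e>0$ on $\p\Omega\cap\Sigma_e(2\delta)$ and $\p_eu^m(\cdot,T/4)<0$ in $\Sigma_e(2\delta)$ for all $e$. The reflection of a cap of height at most $\delta$ in its base then lies in $\Sigma_e(2\delta)$. Comparing $u$ with its reflections, we get $\p_eu\le0$ in $\Sigma_e(\delta)$ for all $t\ge T/4$.

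If $d(x)<\delta/4$, then $x\in\Sigma_e(\delta/2)$ for all $e$ in a spherical cap of fixed size. So $u\ge u(x,t)$ on a cone of fixed volume in $\Omega$ with vertex $x$. Choose a compact set $\Omega'\subset\Omega$ which contains $\{d\ge\delta/4\}$ and half of the volume of each such cone. Then for $t\ge T/4$,
\begin{equation}\label{cone}
u^m(x,t)\le C\int_{\Omega'}u^m\quad\mbox{and}\quad u(x,t)\le C\int_{\Omega'}u\qquad\mbox{if }d(x)<\delta/4 .
\end{equation}
Hence $M\le C\int_{\Omega'}u$. Since $G(x,y)\ge cd(x)$ for $y\in\Omega'$, we get $P\ge cMd$.

Let $\delta_1=\delta/8$. In $\Omega\cap\{x_i>0\}$ we have $\Delta p_i=\p_iu\le0$, while $p_i=0$ on $\{x_i=0\}$ and $p_i=|\nabla P|\nu_i\ge cM\nu_i$ on the rest of the boundary. Thus $p_i/M$ is bounded below there by a fixed positive harmonic function which is odd in $x_i$. Hopf's lemma gives $h_i\ge cM$ in $\overline\Omega_1$.

Let $D=\{\delta/16<d<\delta/4\}$ and $I(t)=\int u\eta$, where $0\le\eta\in C_c^\infty(D)$ and $\eta\not\equiv0$. By \eqref{cone} and \eqref{wh}, $u^m\asymp\int_{\Omega'}u^m$ in $D$. Hence $u\asymp I$ in $D$ and $|I'|=|\int u^m\Delta\eta|\le CI^m$ for $t\ge T/4$. It follows that for $t\ge T/2$ the solution $I(t)^{-1}u(x,t+I(t)^{1-m}s)$ of \eqref{fde} lies between two positive constants on $D\times[-c,0]$. By the interior estimates the spatial derivatives of $u(\cdot,t)$ up to order two are bounded by $CI\le CM$ near $\p\Omega_1$. Since $\|P\|_{L^1}\le CM$, the $C^3$ norm of $P$ in a fixed neighbourhood of $\p\Omega_1$ is at most $CM$. The functions $p_i$ and $\p_i\p_jP$ are odd in $x_i$, and the last two bounds follow.
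\end{proof}

The next lemma is the basis of the paper. Let $\cL=\p_t-mu^{m-1}\Delta$.

\begin{lem}\label{iso}
There are constants $C_1>0$ and $K>1$ such that, in $\overline\Omega_1\times[T/2,T)$ and for $i\ne j$,
\begin{equation}\label{isoeq}
h_j\le K^2h_i,\qquad\mbox{and}\qquad\p_i\p_jP\ge-C_1p_i\quad\mbox{if }x_i,x_j\ge0 .
\end{equation}
If $\chi(s)=(1-e^{-2C_1s})/(2C_1)$, then in $Q=\Omega_1\cap\{x_1>0,\,x_2>0\}$,
\begin{equation}\label{super}
\cL\big(\chi(x_2)p_1\big)\ge0,\qquad \cL(x_1p_2-x_2p_1)=0 .
\end{equation}
\end{lem}
\begin{proof}
We take $i=1$, $j=2$. Differentiating $P_t=-u^m$ and $\Delta P=-u$, we get
\[
\cL p_1=\cL p_2=0,\qquad \cL(\p_1\p_2P)=m(1-m)u^{m-2}\,\p_1u\,\p_2u\ge0\quad\mbox{in }Q.
\]
The function $\p_1\p_2P$ vanishes on $\{x_1x_2=0\}$. By Lemma \ref{collar} and the smoothness of $P(\cdot,T/2)$, we have $\p_1\p_2P+C_1p_1\ge0$ on the parabolic boundary of $Q\times(T/2,T)$ if $C_1$ is large. The maximum principle gives the second inequality in \eqref{isoeq}. Since $\chi''=-2C_1\chi'$,
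\[
\cL\big(\chi(x_2)p_1\big)=2mu^{m-1}\chi'(x_2)\,(\p_1\p_2P+C_1p_1)\ge0 .
\]
The identity in \eqref{super} follows from $\p_1p_2=\p_2p_1$.

The function $x_1p_2-x_2p_1=x_1x_2(h_2-h_1)$ is at most $C\chi(x_2)p_1$ on the parabolic boundary, again by Lemma \ref{collar}. By \eqref{super} this remains true inside. Since $\chi(s)\le s$, we get $h_2\le(1+C)h_1$.
\end{proof}

Let $H(r,t)$ be the mean value of $u(\cdot,t)$ over $B_r$. Then $H$ is nonincreasing in $r$ and $r^nH$ is nondecreasing. If $B_{2r}\subset\Omega$ and $\eta$ is a high power of a cut-off function between $B_r$ and $B_{2r}$, H\"older's inequality gives $|\frac{d}{dt}\int u\eta|\le Cr^{n(1-m)-2}(\int u\eta)^m$. This yields the estimate of M.A.~Herrero and M.~Pierre \cite{HP},
\begin{equation}\label{hp}
H(r,t')^{1-m}\le CH(r,t)^{1-m}+C|t-t'|\,r^{-2}\qquad\forall t,t'>0 .
\end{equation}

\begin{lem}\label{ptwise}
There is $r_0>0$ such that for $0<|x|\le r_0$, $T/2\le t<T$ and all $i$,
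\[
h_i(x,t)+u(x,t)\le CH(|x|,t).
\]
Moreover $u\le C\cC_T$ in $\Omega\times[T/2,T)$.
\end{lem}
\begin{proof}
Choose $r_0$ with $B_{2Kr_0}\subset\Omega_1$. As a function of $z_i=x_i^2$, $P$ has partial derivatives $-h_i/2$. Along the segment from $(y_i^2)$ to $(x_i^2)$ its derivative is $-\frac12\sum h_i(x_i^2-y_i^2)$. So \eqref{isoeq} gives $P(x)\le P(y)$ whenever $K|y|\le|x|\le Kr_0$. The spherical mean $\overline P$ of $P$ satisfies $\overline P'(r)=-rH(r)/n$. Hence for $r=|x|\le r_0$,
\[
P(x/2)-P(x)\le\overline P\Big(\frac{r}{2K}\Big)-\overline P(Kr)\le Cr^2H(r).
\]
By \eqref{isoeq}, $\p_j\log h_i\le C_1$ for $j\ne i$ and $x_j\ge0$, and all the $h_i$ are comparable. Changing one coordinate at a time, we get $h_i(x)\le Ch_j(\sigma x)$ for all $i,j$ and $0\le\sigma\le1$. Therefore $r^2h_i(x)\le C(P(x/2)-P(x))$, and $h_i\le CH$ follows.

On the $x_i$ axis, $u(se_i)=\frac{d}{ds}p_i(se_i)+\sum_{j\ne i}h_j(se_i)$. Averaging over $r/2<s<r$ gives $u(re_i)\le CH(r)$. For a general $x$ we use $u(x)\le u(|x_i|e_i)$ with $|x_i|\ge|x|/\sqrt n$.

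Since $H(r,T)=0$, \eqref{hp} now gives $u\le C\cC_T$ in $B_{r_0}$. This extends to $\Omega$ because $u$ is nonincreasing along rays.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conc}]
Let $J=\int|\nabla P|^2$, $N=\int u^{1+m}=\int\nabla u^m\cdot\nabla P$ and $E=\int|\nabla u^m|^2$. Then $J'=-2N$ and $N'=-(1+m)E$. The function $w=u^m-\frac NJP$ satisfies $\|\nabla w\|_{L^2}^2=E-N^2/J$. With $X=x\cdot\nabla+\frac{n-2}{2}$, the Rellich--Pohozaev identity and an integration by parts give
\[
\int_\Omega u\,XP=-\frac12\int_{\p\Omega}|\nabla P|^2\,x\cdot\nu\le0,\qquad \int_\Omega u\,Xu^m=\Big(\frac{n-2}{2}-\frac{nm}{1+m}\Big)N .
\]
The last coefficient is positive because $m<\frac{n-2}{n+2}$. By Hardy's inequality and the bound $|x|^2u^{1-m}\le C(T-t)$,
\[
cN\le\int_\Omega u\,Xw\le C\big\||x|u\big\|_{L^2}\|\nabla w\|_{L^2}\le C\big((T-t)N\big)^{1/2}\|\nabla w\|_{L^2}.
\]
Hence $Y=NJ^{-\frac{1+m}{2}}$ satisfies
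\[
(\log Y)'=-\frac{1+m}{N}\|\nabla w\|_{L^2}^2\le-\frac{c_0}{T-t}
\]
for some $c_0>0$, so that $Y\le C(T-t)^{c_0}$. Since $(J^{\frac{1-m}{2}})'=-(1-m)Y$ and $J(T)=0$, we get $J^{\frac{1-m}{2}}\le C(T-t)^{1+c_0}$.

By Lemma \ref{collar} and Poincar\'e's inequality, $M\le CJ^{1/2}\le C(T-t)^{\frac{1+c_0}{1-m}}$. The upper bound for $u$ now follows from Lemma \ref{ptwise}, the inequality $H(r)\le CMr^{-n}$ and the monotonicity along rays. Finally let $k=\frac{n(1-m)}{2}>1$. By \eqref{bc}, $(T-t)^{\frac{k}{1-m}}\le C\int u^k\le Cu(0,t)^{k-1}M$, which gives the lower bound for $u(0,t)$.
\end{proof}

\section{Asymptotic radial symmetry}

From now on the hypotheses of Theorem \ref{main} are in force, and $v=u^{-\frac{1-m}{2}}$. Let
\[
L(t)=(T-t)^{1/2}\,v(0,t).
\]
By Theorem \ref{conc}, $L(t)\to0$ as $t\to T$. We first show that $L(t)$ is the width of the peak of $u$.

\begin{lem}\label{core}
For $t'\le t<T$ with $t'$ close to $T$,
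\[
H(L(t),t)\ge c\,u(0,t),\qquad c\,u(0,t)\le u(0,t')\le C\Big(\frac{T-t'}{T-t}\Big)^{C}u(0,t).
\]
\end{lem}
\begin{proof}
Fix $\e\in(0,1)$ with $n\e^2<C_\ast$ and let $r=\e L(t)$. Suppose that $v(re_i,t)\ge2v(0,t)$ for every $i$. By convexity and monotonicity, $v(x,t)\ge v(0,t)\max_i|x_i|/r$. Then $u^{1-m}\le n\e^2(T-t)|x|^{-2}$, that is, $u(\cdot,t)\le\cC_S(\cdot,t)$ for some $S<T$. This is impossible since $u$ survives until time $T$. So $u(re_i,t)\ge cu(0,t)$ for some $i$, and Lemma \ref{ptwise} gives the first inequality.

By this inequality at time $t'$ and \eqref{hp} with $r=L(t')$,
\[
c\,u(0,t')^{1-m}\le Cu(0,t)^{1-m}+C\,\frac{t-t'}{T-t'}\,u(0,t')^{1-m}.
\]
Hence $u(0,t')\le Cu(0,t)$ if $t-t'\le c(T-t')$, and we iterate. The remaining inequality follows from \eqref{bc}.
\end{proof}

For $t$ close to $T$ we define the rescaled solution of \eqref{fde},
\begin{equation}\label{resc}
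u^{[t]}(y,s)=\frac{u\big(L(t)y,\,T+(T-t)s\big)}{u(0,t)} .
\end{equation}
By Lemma \ref{core} and \eqref{wh}, as $t\to T$ these functions lie between two positive constants on each compact subset of $\R^n\times(-\infty,0)$. Let $\cS$ be the set of their limits in $C^\infty_{loc}(\R^n\times(-\infty,0))$ along sequences $t_k\to T$. It is nonempty and compact. Every $V\in\cS$ is a positive solution of \eqref{fde} such that
\begin{equation}\label{Vprop}
V(0,-1)=1,\qquad V_s\le0,\qquad V\le C\cC_0,\qquad V^{-\frac{1-m}{2}}\mbox{ is convex in }y .
\end{equation}
Replacing $t_k$ by $T-\tau(T-t_k)$, we see that $\cS$ is invariant under the maps
\begin{equation}\label{inv}
V\mapsto\frac{V(\ell y,\tau s)}{V(0,-\tau)},\qquad \ell^2=\tau V(0,-\tau)^{m-1},\quad\tau>0 .
\end{equation}

\begin{thm}\label{sym}
For all $i,j$ we have $h_j/h_i\to1$ as $(x,t)\to(0,T)$. Every $V\in\cS$ is radially symmetric.
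\end{thm}
\begin{proof}
Let $\Theta=\limsup_{(x,t)\to(0,T)}h_2/h_1$, which is finite by Lemma \ref{iso}. For the first statement it is enough to show that $\Theta\le1$. Suppose that $\Theta>1$, and let $(x_k,t_k)\to(0,T)$ realize the upper limit. Put $r_k=\max(|x_k|,L(t_k))$, $H_k=H(r_k,t_k)$ and $y_k=x_k/r_k$. Then $r_k\to0$, and $r_k^2H_k^{1-m}\le C(T-t_k)$ by \eqref{hp}. We use the variables
\[
x=r_ky,\qquad t=t_k+r_k^2H_k^{1-m}s,\quad -1\le s\le0,\qquad u_k=\frac{u}{H_k},\qquad P_k=\frac{P-P(r_ke_1,t_k)}{r_k^2H_k}.
\]
After passing to a subsequence, either $r_k=L(t_k)$ for all $k$, in which case we set $D=\R^n$, or $|y_k|=1$ for all $k$, in which case we set $D=\R^n\setminus\{0\}$. We may assume that $y_k$ converges to a point of $D$.

By Lemma \ref{ptwise}, Lemma \ref{core} and \eqref{hp}, the functions $u_k$ and $h_i/H_k$ are bounded on compact subsets of $D\times[-1,0]$. Since $\Delta P_k=-u_k$ and $\p_sP_k=-u_k^m$, the functions $P_k$ are locally bounded in $C^{1,1/2}$ with respect to $y$ and locally uniformly Lipschitz in $s$. So along a subsequence $P_k\to P_\infty$ and $\nabla P_k\to\nabla P_\infty$ locally uniformly. Let
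\[
W=-\Theta\,y_2\,\p_1P_\infty+y_1\,\p_2P_\infty .
\]
By the definition of $\Theta$, $W\ge0$ in $Q_\infty\times[-1,0]$, where $Q_\infty=\{y_1>0,\,y_2>0\}$.

\medskip
\noindent{\bf Claim 1}: $W(\cdot,0)$ does not vanish identically in $Q_\infty$.

Suppose first that $u_k(\cdot,0)\to0$ in $L^1_{loc}(\R^n\setminus\{0\})$. Then $H(\rho r_k,t_k)/H_k\to\rho^{-n}$ for every $\rho>0$. So $P_\infty(\cdot,0)$ is harmonic in $\R^n\setminus\{0\}$, and its gradient is bounded by $C|y|^{1-n}$ by Lemma \ref{ptwise}. The flux of $-\nabla P_\infty$ through $\p B_1$ is $|B_1|$. Hence $-\nabla P_\infty(y,0)=y/(n|y|^n)$ and $W(\cdot,0)>0$ in $Q_\infty$.

Otherwise, along a subsequence, \eqref{wh} and \eqref{bc} bound $u_k$ from below on compact subsets of $D\times[-1,0]$. Then $u_k\to u_\infty>0$ and $P_k\to P_\infty$ smoothly in $D\times(-1,0]$, and as in Lemma \ref{iso},
\[
W_s-mu_\infty^{m-1}\Delta W=2m(\Theta-1)u_\infty^{m-1}\,\p_1\p_2P_\infty .
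\]
Suppose that $W(\cdot,0)\equiv0$ in $Q_\infty$. Then $W_s\le0=\Delta W$ at $s=0$. So the nonnegative function $-\p_1P_\infty(\cdot,0)$ is nondecreasing in $y_2$ in $Q_\infty$.

On the other hand this function tends to $0$ as $y_2\to\infty$. Indeed, since $u\le C\cC_T$, there is $K_0\ge1$ with $v(x,t)\ge2v(0,t)$ for $|x|\ge K_0L(t)$. For such $x$ and $R\ge1$, convexity gives $v(Rx,t)\ge Rv(x,t)/2$. Hence $u_k(y,0)\le C|y|^{-\frac2{1-m}}$ for $|y|\ge K_0$. As $\frac{2}{1-m}<n$, Lemma \ref{ptwise} gives $|\p_1P_\infty(y,0)|\le C|y_1||y|^{-\frac{2}{1-m}}$ for $|y|\ge K_0$.

Therefore $\p_1P_\infty(\cdot,0)\equiv0$. By \eqref{isoeq} the whole gradient vanishes, which contradicts $u_\infty>0$. This proves Claim 1.

\medskip
We now carry the positivity of $W$ to the point $y_k$. Since $u_k$ may tend to zero, we need an argument which uses only an upper bound for $u_k$. Let
\[
z_k=\frac{(\Theta-1)\chi(x_2)p_1-(x_1p_2-x_2p_1)}{H_k\,x_1x_2}=\frac{1}{H_k}\Big((\Theta-1)\frac{\chi(x_2)}{x_2}h_1+h_1-h_2\Big).
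\]
We regard $z_k$ as a function of $s$ and of $Y=(Y_1,Y_2,y_3,\dots,y_n)\in\R^{n+4}$, where $Y_1,Y_2\in\R^3$, $|Y_1|=y_1$ and $|Y_2|=y_2$. Let $\widehat D\subset\R^{n+4}$ be the connected open set which corresponds to $D$. By \eqref{super},
\[
\p_sz_k\ge mu_k^{m-1}\Delta_Yz_k\qquad\mbox{where }Y_2\ne0 .
\]
Since $\chi(\sigma)/\sigma=1-C_1\sigma+O(\sigma^2)$, the difference of $z_k$ and a smooth function has no spatial local minimum on $\{Y_2=0\}$. So $z_k$ can be compared with smooth subsolutions. By the choice of $\Theta$ and $(x_k,t_k)$,
\begin{equation}\label{zk}
z_k\ge-o(1)\ \mbox{ on compact subsets of }\widehat D\times[-1,0],\qquad z_k(y_k,0)\to0 .
\end{equation}

\medskip
\noindent{\bf Claim 2}: Let $\overline B_R(Y^0)\subset\widehat D$, $0<\rho<R'<R$ and $0<\tau\le1$. If $z_k\ge\e>0$ on $\overline B_\rho(Y^0)\times[-\tau,0]$ for large $k$, then there is $\e'>0$ such that $z_k\ge\e'$ on $\overline B_{R'}(Y^0)\times[-\tau/2,0]$ for large $k$.

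We have $mu_k^{m-1}\ge c_1>0$ on $\overline B_R(Y^0)\times[-1,0]$. For $N\ge2(n+2)$ let
\[
\zeta=\Big(\frac{\rho}{|Y-Y^0|}\Big)^N-\Big(\frac\rho R\Big)^N,\qquad \Lambda=\frac{c_1N^2}{2R^2}.
\]
In the annulus $\rho\le|Y-Y^0|\le R$ we have $0\le\zeta\le1$ and $c_1\Delta_Y\zeta\ge\Lambda\zeta$. Hence $\e(e^{\Lambda s}\zeta-e^{-\Lambda\tau})$ is a subsolution there. It is at most $\e$ on the inner sphere, and it is nonpositive on the outer sphere and at $s=-\tau$. By \eqref{zk} it is at most $z_k+o(1)$. For $|Y-Y^0|\le R'$ and $N$ large, $\zeta\ge\frac12(\rho/R')^N\ge2e^{-\Lambda\tau/2}$. This proves Claim 2.

\medskip
In $Q_\infty\times[-1,0]$ we have $z_k\to W/(y_1y_2)$ locally uniformly. So by Claim 1 the hypothesis of Claim 2 holds on some small ball. Applying Claim 2 along a finite chain of balls in $\widehat D$, we get $\liminf z_k(y_k,0)>0$. This contradicts \eqref{zk}, and so $\Theta\le1$.

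Finally, $\Delta(x_ip_j-x_jp_i)=x_i\p_ju-x_j\p_iu$. By the first statement and Lemma \ref{ptwise}, $x_ip_j-x_jp_i=o(|x|^2u(0,t))$ as $(x,t)\to(0,T)$. Rescaling as in \eqref{resc}, we get $y_i\p_jV=y_j\p_iV$ for every $V\in\cS$.
\end{proof}

\section{Convergence along a sequence of times}

The aim of this section is to show that $U_{0,1}\in\cS$. Radial symmetry and \eqref{Vprop} are not enough for this. They also hold, with $S=0$ and a suitable $A$, for the Barenblatt solutions
\[
\mathcal B_{S,A}(y,s)=\left(\frac{C_\ast(S-s)}{|y|^2+A(S-s)^{-\frac{2}{n-2-nm}}}\right)^{\frac1{1-m}},\qquad A>0,
\]
which form one of the ordered families below $\cC_S$ in \cite{Hu}. We first use this family as a lower barrier.

\begin{lem}\label{below}
For every $\eta>0$ there is $K_1$ such that $u\le(1+\eta)\cC_T$ for $|x|\ge K_1L(t)$ and $t$ close to $T$.
\end{lem}
\begin{proof}
If not, the inequality fails at points $(x_k,t_k)$ with $t_k\to T$ and $|x_k|/L(t_k)\to\infty$. We may assume that $u^{[t_k]}\to V\in\cS$. Let $\vartheta=(1+\eta)^{-\frac{1-m}2}<1$. By the convexity of $v$ on the segment from $0$ to $x_k$ and the radial symmetry of $V$,
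\[
V(y,-1)^{-\frac{1-m}{2}}\le1+\vartheta\,C_\ast^{-1/2}|y|\qquad\forall y\in\R^n .
\]
Choose $S>0$ with $(1+S)\vartheta^2<1$. Then $V\ge\mathcal B_{S,A}$ at $s=-1$ if $A$ is large. By the comparison principle in $\R^n$ \cite{HP} this holds for $-1\le s<0$. As $s\to0$ we get a contradiction with $V\le C\cC_0$.
\end{proof}

Next we use $U_{T,\lambda}$ as an upper barrier. This is where the boundary condition selects the profile.

\begin{lem}\label{alt}
There is $V\in\cS$ such that either $V(\cdot,-1)\in L^1(\R^n)$, or $V(0,s)\ge c|s|^\alpha$ for $-1\le s<0$.
\end{lem}
\begin{proof}
Let $g(t)=L(t)(T-t)^{-b}$, so that $u(0,t)=g(t)^{-\frac2{1-m}}(T-t)^\alpha$. If $g$ is bounded near $T$, choose $t_k\to T$ with $g\le2g(t_k)$ on $[t_k,T)$. Any limit of $u^{[t_k]}$ has the second property.

Suppose that $g$ is unbounded. By Lemma \ref{qlem} there is $\eta>0$ such that for every $\lambda$,
\[
U_{T,\lambda}=(1+\eta)\cC_T\qquad\mbox{on the sphere }|x|=\rho_\lambda(t):=\rho_0\lambda^{-1}(T-t)^b .
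\]
Let the conclusion of Lemma \ref{below} hold with this $\eta$ for $t\ge t_1$. For small $\lambda$ we have $\rho_\lambda(t_1)>\max(K_1L(t_1),\mbox{diam}\,\Omega)$. Since $g$ is unbounded, there is a first time $t_\lambda\in(t_1,T)$ at which $\rho_\lambda=K_1L$, and $t_\lambda\to T$ as $\lambda\to0$.

The region $\{x\in\Omega:|x|>\rho_\lambda(t)\}$ is empty at time $t_1$, and $u\le U_{T,\lambda}$ on its boundary for $t_1\le t\le t_\lambda$. Hence $u\le U_{T,\lambda}$ in this region at time $t_\lambda$. In the variables \eqref{resc} this reads
\[
u^{[t_\lambda]}(y,-1)\le(\rho_0/K_1)^{\frac{2}{1-m}}f(\rho_0y/K_1)\qquad\forall|y|\ge K_1 .
\]
Any limit as $\lambda\to0$ has the first property.
\end{proof}

Let $\mathcal R$ be the class of positive smooth radially symmetric solutions $V$ of \eqref{fde} in $\R^n\times(-\infty,0)$ which are nonincreasing in $r=|y|$ and in $s$ and are bounded by a multiple of $\cC_0$. It contains $\cS$ and, by Lemma \ref{qlem}, every $U_{0,\lambda}$. For $V\in\mathcal R$ let $P_V(y,s)=\int_s^0V^m(y,s')\,ds'$. Then $-\Delta P_V=V$ and $0<P_V\le C|s|^{\frac1{1-m}}r^{-\mu}$.

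We recall the principle of Sturm in the form we need. Let $\phi(r,s)$ be a smooth radially symmetric solution of $\phi_s=\widetilde a\Delta\phi$, $\widetilde a>0$, in $\R^n\times[s_1,s_2]$ which tends to $0$ uniformly as $r\to\infty$.
\begin{itemize}
\item[(S)] If $\phi(\cdot,s_2)$ has nonzero values of alternating sign at $0\le r_1<\dots<r_N$, then there are $0\le r_1'<\dots<r_N'$ such that $\phi(r_i',s_1)$ has the same sign as $\phi(r_i,s_2)$ for every $i$.
\end{itemize}
Indeed, by the maximum principle the component of $\{\phi\ne0\}$ in $[0,\infty)\times[s_1,s_2]$ which contains $(r_i,s_2)$ reaches $s=s_1$. Paths in components of opposite sign are disjoint, so they keep their order.

\begin{lem}\label{centre}
Let $V_1,V_2\in\mathcal R$ and $V_1(\cdot,-1)\in L^1(\R^n)$. Then $P_{V_2}(0,s)\le CP_{V_1}(0,s)$ for $-1\le s<0$.
\end{lem}
\begin{proof}
For $1<A\le2$ and $\ell>0$ the function
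\[
\widetilde P(y,s)=A\ell^{-\mu}P_{V_1}\big(y/\ell,\,A^{m-1}(s+1)-1\big)
\]
solves the differential equation in \eqref{pot} and is still positive at $s=0$. Let $\phi=\widetilde P-P_{V_2}$ and $M_i(r)=\int_0^rV_i(\rho,-1)\rho^{n-1}d\rho$. Then
\[
-r^{n-1}\phi_r(r,-1)=A\ell^{\,n-\frac{2}{1-m}}M_1(r/\ell)-M_2(r)=:\psi(r).
\]
Let $r>0$ be a zero of $\psi$. As $\ell\to0$ we have $r\to0$, because $M_1$ is bounded. We also have $r/\ell\to\infty$, because $(r/\ell)^{-n}M_1(r/\ell)\le C\ell^{\frac2{1-m}}$. Both limits are uniform in $A$ and in the choice of the zero. Now $\rho M_2'/M_2\to n$ as $\rho\to0$. Since $V_1(\cdot,-1)$ is monotone and integrable, $\rho M_1'/M_1\to0$ as $\rho\to\infty$. So we can fix $\ell$, independent of $A$, such that $\psi'<0$ at every positive zero of $\psi$.

Thus $\phi(\cdot,-1)$ cannot decrease after it has increased. As it tends to $0$ at infinity, it cannot be negative at one radius and positive at a larger one. By \eqref{diff} and (S) the same is true at all later times. If $\phi(0,s)<0$ for some $s<0$, then $\widetilde P\le P_{V_2}$ at time $s$ and hence afterwards. This is impossible since $P_{V_2}\to0$ as $s\to0$. So $\phi(0,s)\ge0$, and we let $A\to1$.
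\end{proof}

\begin{thm}\label{seq}
$U_{0,1}\in\cS$. In particular $f^{-\frac{1-m}{2}}$ is convex.
\end{thm}
\begin{proof}
Let $V$ be given by Lemma \ref{alt}, and put $\sigma(s)=|s|^{-\kappa}P_V(0,s)$ for $-1\le s<0$. Lemma \ref{centre} with $V_1=U_{0,1}$ shows that $\sigma$ is bounded above. It is also bounded below by a positive constant. This follows from Lemma \ref{centre} with $V_1=V$ in the first case of Lemma \ref{alt}, and by integration in the second.

Suppose that $\sigma$ has no limit as $s\to0$. Choose $\lambda$ such that $\liminf\sigma<\lambda^\mu F(0)<\limsup\sigma$ and such that $U_{0,\lambda}(\cdot,-1)$ and $V(\cdot,-1)$ have different masses. Let $\phi=P_V-\Pi_{0,\lambda}$. Then $\phi(\cdot,-1)$ is real analytic and has a fixed sign near infinity, so it has finitely many zeros in $r$. But $\phi(0,s)$ changes sign infinitely often. If $\phi(0,s_1)\phi(0,s_2)<0$ with $s_1<s_2$, then by (S) an alternating sequence of length $N$ at time $s_2$ which starts at $r=0$ produces one of length $N+1$ at time $s_1$ which starts at $r=0$. So there are arbitrarily long alternating sequences at time $-1$, a contradiction.

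Hence $\sigma$ has a positive finite limit. Since $V(0,s)$ is monotone, difference quotients show that $|s|^{-\alpha}V(0,s)$ has a positive finite limit too. Letting $\tau\to0$ in \eqref{inv} and using the compactness of $\cS$, we obtain $\widetilde V\in\cS$ with $\widetilde V(0,s)=|s|^\alpha=U_{0,1}(0,s)$ for all $s<0$.

The radially symmetric function $w=\widetilde V^m-U_{0,1}^m$ satisfies $w=O(r^2)$ and $\Delta w=\p_s(\widetilde V-U_{0,1})$. If $w=O(r^{2j})$ as $r\to0$ for all $s$, then $\Delta w=O(r^{2j})$, and so $w=O(r^{2j+2})$. Thus $w$ vanishes to infinite order at $r=0$, and $w\equiv0$ by analyticity.
\end{proof}

\section{Convergence in relative error}

It remains to pass from a sequence of times to all times. We write $U=U_{1,1}$ and $\Pi=\Pi_{1,1}$, and we let $\p_S\Pi$, $\p_\lambda\Pi$ denote the derivatives of $\Pi_{S,\lambda}$ at $(S,\lambda)=(1,1)$. They solve the linearized equation
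\begin{equation}\label{lin}
\varphi_t=mU^{m-1}\Delta\varphi\qquad\mbox{in }\R^n\times(0,1).
\end{equation}
With $\varphi=(1-t)^\kappa\phi(y,s)$, $y=(1-t)^{-b}x$ and $s=-\log(1-t)$, this equation becomes
\[
\phi_s=\cA\phi:=a\Delta\phi-b\,y\cdot\nabla\phi+\kappa\phi=\frac a\omega\,\mbox{div}(\omega\nabla\phi)+\kappa\phi ,
\]
where $a=mf^{m-1}$ and $\omega$ is given by \eqref{omega}. The solutions $\p_S\Pi$ and $\p_\lambda\Pi$ become $e^sf^m$ and $Z=\mu F+rF'$.

Since $m<\frac{n-2}{n+2}$, we have $a\ge c(1+r)^4$. So $\omega\asymp1$, and by the Hardy inequality and Rellich's theorem $D^{1,2}(\R^n)$ is compactly embedded in $\mathcal H=L^2(\omega a^{-1}dy)$. The form $\mathcal Q(\phi)=\int\omega|\nabla\phi|^2-\kappa\|\phi\|_{\mathcal H}^2$ on $D^{1,2}(\R^n)$ therefore defines $-\cA$ as a self-adjoint operator with discrete spectrum. By \eqref{Fbd}, $f^m$ and $Z$ are eigenfunctions of $\cA$ with eigenvalues $1$ and $0$.

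\begin{lem}\label{spec}
There is $\gamma_0>0$ such that on even functions orthogonal to $f^m$ and $Z$ all eigenvalues of $\cA$ are at most $-\gamma_0$.
\end{lem}
\begin{proof}
We expand in spherical harmonics, of which only the even degrees occur. Let $v_f=f^{-\frac{1-m}2}$. By Theorem \ref{seq}, $v_f-rv_f'$ is nonincreasing. So $-\Delta Z=\frac{2f}{(1-m)v_f}(v_f-rv_f')$ changes sign at most once, from positive to negative, and the same is then true of $-Z'$. Since $Z(0)>0$ and $Z<0$ near infinity, $Z$ has exactly one zero $r_1$.

Thus $Z$ is a first Dirichlet eigenfunction both inside and outside $B_{r_1}$, and $\mathcal Q\ge0$ on radial functions which vanish at $r_1$. If $\cA$ had three independent radial eigenfunctions with nonnegative eigenvalues, a two-dimensional subspace of their span would vanish at $r_1$. On this subspace $\mathcal Q=0$, so it would lie in the kernel of $\cA$. This is impossible, since a regular radial solution of $\cA\phi=0$ is determined by $\phi(0)$.

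The largest eigenvalue in degree two has an eigenfunction $y_1y_2k(r)$ with $k\ge0$. By Lemma \ref{qlem}, the function $y_1y_2q\in D^{1,2}(\R^n)$ satisfies
\[
\cA(y_1y_2q)=y_1y_2\Big(a\big(q''+\tfrac{n+3}{r}q'\big)-brq'+\alpha q\Big)=y_1y_2\,\frac{2aq'}{r},\qquad q'<0 .
\]
Taking the inner product with $y_1y_2k$, we see that this eigenvalue is negative. The largest eigenvalue decreases as the degree increases, which completes the proof.
\end{proof}

\begin{lem}\label{lindec}
There is $C_0=C_0(n,m)$ with the following property. If $\varphi$ is a classical solution of \eqref{lin} which is even in $x$ and satisfies $|\varphi|\le U^m$, then there are $c_1,c_2$ with $|c_1|+|c_2|\le C_0$ such that
\[
|\varphi-c_1\p_S\Pi-c_2\p_\lambda\Pi|\le C_0(1-t)^{\gamma_0}\Pi\qquad\mbox{in }\R^n\times[1/2,1).
\]
\end{lem}
\begin{proof}
We have $|\phi|\le e^sf^m\le Ce^s(1+r)^{2-n}$. We test the equation for $\phi$ with an eigenfunction of $\cA$ cut off at radius $R$. The cut-off produces an error $O(R^{1-n/2})$, so each Fourier coefficient of $\phi$ evolves by the exponential of its eigenvalue. By Lemma \ref{spec}, $\phi=c_1e^sf^m+c_2Z+\phi^\perp$ with bounded $c_1,c_2$ and $\|\phi^\perp(s)\|_{\mathcal H}\le Ce^{-\gamma_0s}$.

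Let $\zeta_1=r^{2-n}-r^{1-n}$. Then $(\cA+\gamma_0)\zeta_1\le-cr^{3-n}+Cr^{2-n}\le0$ outside a fixed large ball $B_R$. By interior estimates, $|\phi^\perp|\le Ce^{-\gamma_0s}$ in $\overline B_R$ for $s\ge1/2$. The maximum principle outside $B_R$ then gives $|\phi^\perp|\le Ce^{-\gamma_0s}\zeta_1$ there for $s\ge1/2$. Hence $|\phi^\perp|\le Ce^{-\gamma_0s}F$.
\end{proof}

We say that a potential $P$ is \emph{$\e$-close} to $\Pi_{S,\lambda}$ at a time $t<S$ if
\[
(1-\e)\Pi_{S,\lambda}(x,t)-\e^2\Pi_{S,\lambda}(0,t)\le P(x,t)\le(1+\e)\Pi_{S,\lambda}(x,t)\qquad\forall x\in\R^n .
\]
The function $(1-t)^{-\kappa}\Pi$ is nonincreasing in $t$, and $\kappa>1$. So if $P$ is $\e$-close to $\Pi$ at time $0$, the comparison principle gives
\begin{equation}\label{sand}
\Pi(x,t+\e)-\e^2F(0)\le P(x,t)\le\Pi(x,t-\e)\qquad\forall x\in\R^n,\ t\ge0 .
\end{equation}

\begin{lem}\label{improve}
There are $\theta\in(0,1/4)$ and $\e_0>0$, depending only on $n$ and $m$, with the following property. Let $P$ be the potential of a solution of \eqref{dp} in any smooth bounded domain, and let $P$ be even in $x$. If $P$ is $\e$-close to $\Pi$ at time $0$ with $0<\e\le\e_0$, then at time $1-\theta$ it is $\frac\e2$-close to some $\Pi_{S,\lambda}$ with $|S-1|+|\lambda-1|\le C_0\e$.
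\end{lem}
\begin{proof}
The number $\theta$ is chosen at the end. In this proof $C$ depends only on $n,m$, while $C_\theta$ and $c_\theta$ may depend on $\theta$ too. Let $P_k$, $u_k$, $\Omega_k$ satisfy the hypothesis with $\e_k\to0$. It is enough to prove the conclusion along a subsequence. Outside $\Omega_k$ we have $|x|^{2-n}\le C\e_k^2$, so the domains exhaust $\R^n$.

By \eqref{sand} and \eqref{dq}, $u_k\to U$ locally uniformly in $\R^n\times(0,1)$, and hence smoothly. Also $u_k^m\le CF$ for $t\ge1/2$. By \eqref{sand}, \eqref{diff} and the Schauder estimates, a subsequence of $(P_k-\Pi)/\e_k$ converges locally uniformly to an even solution $\varphi$ of \eqref{lin} with $|\varphi|\le U^m$. Let $c_1,c_2$ be given by Lemma \ref{lindec}, and put
\[
\Pi_k=\Pi_{1+c_1\e_k,\,1+c_2\e_k},\qquad w_k=\frac{P_k-\Pi_k}{\e_k},\qquad N=\theta^{\kappa+(n-2)b}.
\]
Let $1-2\theta\le t\le1-\theta$ and $R\ge2$. For large $k$ we have $C^{-1}N\le|x|^{n-2}\Pi_k\le CN$ when $|x|\ge1$. By Lemma \ref{lindec}, \eqref{sand} and \eqref{Fbd} we also have, for large $k$,
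\begin{gather*}
|w_k|\le C\theta^{\gamma_0}\Pi_k\ \mbox{ in }\overline B_R,\qquad -CN\e_k\le w_k\le0\ \mbox{ outside }\Omega_k,\\
-C_\theta F-C\e_k\le w_k\le C_\theta F\ \mbox{ in }\R^n .
\end{gather*}

In $\Omega_k\setminus B_R$ the function $w_k$ solves $\p_tw_k=\widetilde a\Delta w_k$ with $\widetilde a\ge c_\theta|x|^4$, by \eqref{diff}. The functions $\zeta_1=r^{2-n}-r^{1-n}$ and $\zeta_0=1+r^{-1/2}$ satisfy $-\widetilde a\Delta\zeta_i\ge c_\theta R\,\zeta_i$ there. So with $E(t)=e^{-c_\theta R(t-1+2\theta)}$ the functions $E\zeta_i$ are supersolutions, and the maximum principle gives
\[
-\Psi-C\e_k(N+E\zeta_0)\le w_k\le\Psi,\qquad \Psi=C\theta^{\gamma_0}Nr^{2-n}+C_\theta E\zeta_1 .
\]
We choose $R=R(\theta)$ so large that $(1+C_\theta)E(1-\theta)\le\theta^{\gamma_0}N$. Then at $t=1-\theta$ and for large $k$,
\[
-C\theta^{\gamma_0}\e_k\Pi_k-C\theta^{(n-2)b}\e_k^2\,\Pi_k(0,1-\theta)\le P_k-\Pi_k\le C\theta^{\gamma_0}\e_k\Pi_k\qquad\mbox{in }\R^n .
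\]
Since $b>0$, we can fix $\theta$ with $C\theta^{\gamma_0}\le1/2$ and $C\theta^{(n-2)b}\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\e\le\min(\e_0,1/2)$ with $C_0\e\le\theta/2$.

\medskip
\noindent{\bf Step 1}: At some time $P$ is $\e$-close to some $\Pi_{S,\lambda}$.

By Theorem \ref{seq} there are times $t_k\to T$ such that the solutions $u_k(y,t)=u^{[t_k]}(y,t-1)$ satisfy $u_k(\cdot,0)\to f$ locally uniformly. Let $P_k$ be their potentials and $v_k=u_k(\cdot,0)^{-\frac{1-m}{2}}$. By convexity, $v_k(y)\ge\frac{|y|}{R}\big(v_k(Ry/|y|)-1\big)$ for $|y|\ge R$. Since $f(R)^{-\frac{1-m}2}/R\to\infty$ as $R\to\infty$, for every $\eta\in(0,1)$ we have
\[
u_k(\cdot,0)\le f+\eta\,\cC_{1/2}(\cdot,0)\qquad\mbox{for large }k .
\]
Let $\Xi=\Gamma\ast\cC_{1/2}=c(\frac12-t)^{\frac1{1-m}}|y|^{-\mu}$. The function $\Pi(y,(1-\eta)^{1-m}t)+\eta\,\Xi(y,t)$ is a convex combination of the solutions $(1-\eta)^{-1}\Pi(y,(1-\eta)^{1-m}t)$ and $\Xi$. So for $t<1/2$ it is a supersolution of \eqref{pot}, infinite at the origin, and it lies above $P_k$ at $t=0$. Letting $t\to1/2$, we get
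\[
P_k(\cdot,1/2)\le\Pi(\cdot,(1-\eta)^{1-m}/2)\le(1+C\eta)\Pi(\cdot,1/2).
\]
The Green functions of the rescaled domains converge to $\Gamma$, and $F$ vanishes at infinity. Hence $\delta_k=\sup(F-P_k(\cdot,0))_+\to0$, and $P_k\ge\Pi-\delta_k$ for $t\ge0$ by comparison. So for $\eta$ small and $k$ large $P_k$ is $\e$-close to $\Pi$ at time $1/2$. The family $\Pi_{S,\lambda}$ and the notion of closeness are invariant under the scalings and time translations of \eqref{fde}, and Step 1 follows.

\medskip
\noindent{\bf Step 2}: Convergence of the parameters.

We apply Lemma \ref{improve} repeatedly after rescaling. We obtain $t_j$, $S_j$, $\lambda_j$, $j\ge0$, such that $P$ is $\e_j$-close to $\Pi_{S_j,\lambda_j}$ at time $t_j$, where $\e_j=2^{-j}\e$. With $\tau_j=S_j-t_j$ they satisfy
\[
t_{j+1}=S_j-\theta\tau_j,\qquad|S_{j+1}-S_j|\le C_0\e_j\tau_j,\qquad|\lambda_{j+1}/\lambda_j-1|\le C_0\e_j .
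\]
Hence $\theta/2\le\tau_{j+1}/\tau_j\le3\theta/2$, and $\lambda_j$ converges to some $\lambda>0$. The sequences $t_j$ and $S_j$ have a common limit. It equals $T$, because $P(0,t_j)>0$ and $\sup P(\cdot,t_j)\to0$. Moreover
\[
|S_j-T|\le C\e_j\tau_j,\qquad|\lambda_j/\lambda-1|\le C\e_j,\qquad\e_j\le C\tau_j^{\gamma_1},\qquad\gamma_1=\min\Big(b,\frac{\log2}{\log(2/\theta)}\Big).
\]
Write $\Pi_\ast=\Pi_{T,\lambda}$ and $U_\ast=U_{T,\lambda}$. Using the rescaled form of \eqref{sand} on each interval $[t_j,t_{j+1}]$ together with \eqref{Fbd}, we get for $t$ close to $T$,
\begin{equation}\label{final}
P\le C\Pi_\ast,\qquad|P-\Pi_\ast|\le C(T-t)^{\gamma_1}\Pi_\ast(0,t)\qquad\mbox{in }\R^n .
\end{equation}
By \eqref{dq} with $\tau=T-t$ and \eqref{Feq}, we also have $u\le CU_\ast$.

\medskip
\noindent{\bf Step 3}: The relative error.

Let $\ell=(T-t)^b$, $R=(T-t)^{-\gamma_1/n}$, $M_\ast(t)=\int_{\R^n}U_\ast\,dx$ and $g=G(\cdot,0)/\Gamma$. Then $R\ell\le R^{-2}$. We claim that
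\begin{equation}\label{Prel}
P=\big(1+O(R^{-2})\big)\,g\,\Pi_\ast\qquad\mbox{uniformly in }\Omega .
\end{equation}
For $|x|\le R\ell$ we have $\Pi_\ast\ge cR^{2-n}\Pi_\ast(0,t)$ and $g=1+O(R\ell)$. So \eqref{Prel} follows there from \eqref{final}.

For $|x|\ge R\ell$ the bound $f\le Cr^{-n-2}$ gives
\[
\Pi_\ast=\big(1+O(R^{-2})\big)M_\ast\Gamma,\qquad u\le CM_\ast\ell^2|x|^{-n-2}.
\]
Let $\zeta$ be the Green potential of the restriction of $u$ to $\{|x|\ge R\ell\}$. The radial majorant of this restriction has mass at most $CM_\ast R^{-2}$, so Newton's theorem gives $\zeta\le CM_\ast R^{-2}\Gamma$. Outside $B_{r_0}$ both $\zeta$ and $|\Delta\zeta|$ are at most $CM_\ast R^{-2}$, and so $\zeta\le CM_\ast R^{-2}d$ there. Therefore $0\le\zeta\le CR^{-2}M_\ast G(\cdot,0)$ in $\Omega$. The function $P-\zeta-M_\ast G(\cdot,0)$ is harmonic in $\Omega\setminus\overline B_{R\ell}$ and vanishes on $\p\Omega$. On $\p B_{R\ell}$ it is $O(R^{-2})M_\ast G(\cdot,0)$. The maximum principle gives \eqref{Prel} in the rest of $\Omega$.

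Finally we insert \eqref{Prel} in \eqref{dq} with $\tau=(T-t)/R$. By \eqref{Fbd} and \eqref{Feq}, $-\p_t\Pi_\ast=U_\ast^m\asymp\Pi_\ast/(T-t)$ and $|\p_t^2\Pi_\ast|\le C\Pi_\ast/(T-t)^2$. Hence $u^m=(1+O(R^{-1}))\,g\,U_\ast^m$ uniformly in $\Omega$. This is \eqref{rel} with $\gamma=\gamma_1/n$.
\end{proof}

\begin{thebibliography}{CMS}
\small
\bibitem[BH]{BH} J.G.~Berryman and C.J.~Holland, Stability of the separable solution for fast diffusion, Arch. Rational Mech. Anal. 74 (1980), 379--388.
\bibitem[BF1]{BF1} M.~Bonforte and A.~Figalli, Sharp extinction rates for fast diffusion equations on generic bounded domains, Comm. Pure Appl. Math. 74 (2021), 744--789.
\bibitem[BF2]{BF2} M.~Bonforte and A.~Figalli, The Cauchy--Dirichlet problem for the fast diffusion equation on bounded domains, Nonlinear Anal. 239 (2024), arXiv:2308.08394.
\bibitem[BGV]{BGV} M.~Bonforte, G.~Grillo and J.L.~V\'azquez, Behaviour near extinction for the fast diffusion equation on bounded domains, J. Math. Pures Appl. 97 (2012), 1--38.
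\bibitem[CMS]{CMS} B.~Choi, R.J.~McCann and C.~Seis, Asymptotics near extinction for nonlinear fast diffusion on a bounded domain, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem[DKS]{DKS} P.~Daskalopoulos, J.~King and N.~Sesum, Extinction profile of complete non-compact solutions to the Yamabe flow, arXiv:1306.0859.
\bibitem[FS]{FS} E.~Feireisl and F.~Simondon, Convergence for semilinear degenerate parabolic equations in several space dimensions, J. Dynam. Differential Equations 12 (2000), 647--673.
\bibitem[FLN]{FLN} D.G.~de Figueiredo, P.-L.~Lions and R.D.~Nussbaum, A priori estimates and existence of positive solutions of semilinear elliptic equations, J. Math. Pures Appl. 61 (1982), 41--63.
\bibitem[F]{F} A.~Friedman, On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations, J. Math. Mech. 7 (1958), 43--59.
\bibitem[GK]{GK} V.A.~Galaktionov and J.R.~King, Fast diffusion equation with critical Sobolev exponent in a ball, Nonlinearity 15 (2002), 173--188.
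\bibitem[GP]{GP} V.A.~Galaktionov and L.A.~Peletier, Asymptotic behaviour near finite-time extinction for the fast diffusion equation, Arch. Rational Mech. Anal. 139 (1997), 83--98.
\bibitem[GT]{GT} D.~Gilbarg and N.S.~Trudinger, Elliptic partial differential equations of second order, Springer, Berlin, 2001.
\bibitem[HP]{HP} M.A.~Herrero and M.~Pierre, The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$, Trans. Amer. Math. Soc. 291 (1985), 145--158.
\bibitem[Hu]{Hu} K.M.~Hui, Asymptotic behaviour of solutions of the fast diffusion equation near its extinction time, arXiv:1407.2696.
\bibitem[JX1]{JX1} T.~Jin and J.~Xiong, Regularity of solutions to the Dirichlet problem for fast diffusion equations, arXiv:2201.10091.
\bibitem[JX2]{JX2} T.~Jin and J.~Xiong, Extinction profiles for the Sobolev critical fast diffusion equation in bounded domains. I. One bubble dynamics, Arch. Ration. Mech. Anal. 250 (2026), arXiv:2407.06757.
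\bibitem[K]{K} J.R.~King, Self-similar behaviour for the equation of fast nonlinear diffusion, Phil. Trans. Roy. Soc. London Ser. A 343 (1993), 337--375.
\bibitem[Ko]{Ko} N.~Korevaar, Convex solutions to nonlinear elliptic and parabolic boundary value problems, Indiana Univ. Math. J. 32 (1983), 603--614.
\bibitem[LSU]{LSU} O.A.~Ladyzhenskaya, V.A.~Solonnikov and N.N.~Ural'ceva, Linear and quasilinear equations of parabolic type, Amer. Math. Soc., Providence, 1968.
\bibitem[LV]{LV} K.A.~Lee and J.L.~V\'azquez, Parabolic approach to nonlinear elliptic eigenvalue problems, Adv. Math. 219 (2008), 2006--2028.
\bibitem[PZ]{PZ} M.A.~Peletier and H.~Zhang, Self-similar solutions of a fast diffusion equation that do not conserve mass, Differential Integral Equations 8 (1995), 2045--2064.
\bibitem[Pi]{Pi} M.~Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, Nonlinear Anal. 6 (1982), 175--187.
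\bibitem[PS]{PS} M.~del Pino and M.~S\'aez, On the extinction profile for solutions of $u_t=\Delta u^{(N-2)/(N+2)}$, Indiana Univ. Math. J. 50 (2001), 611--628.
\bibitem[S]{S} O.~Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007), 557--578.
\bibitem[SWZ]{SWZ} Y.~Sire, J.~Wei and Y.~Zheng, Extinction behaviour for the fast diffusion equations with critical exponent and Dirichlet boundary conditions, arXiv:2006.01308.
\bibitem[V]{V} J.L.~V\'azquez, Smoothing and decay estimates for nonlinear diffusion equations, Oxford University Press, Oxford, 2006.
\end{thebibliography}

\end{document}
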